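\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Optimal volume inequalities for minimal submanifolds and cycles in flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a flat torus. We weight the volume of a submanifold of $T$ by a theta function and prove a monotonicity theorem for the weighted volume. It follows that in a rectangular torus the closed minimal submanifolds of least volume are coordinate subtori, in every dimension and codimension. By letting the flat metric move together with the weight, we then obtain two optimal inequalities for arbitrary lattices. No homologically nontrivial cycle, with coefficients in $\Z$ or $\Z_2$, has smaller volume than all subtori of $T$. In a complex torus, the volume of a subvariety is at least its multiplicity at any point times the least volume of a complex subtorus. The latter extends Koll\'ar's multiplicity bound for theta divisors to all subvarieties of polarized abelian varieties.
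\end{abstract}

\section{Introduction}

Let $\Sigma$ be a $k$-dimensional closed minimal submanifold of the unit sphere, and let $\Theta(\Sigma,p)$ be its density at a point $p$. The monotonicity theorem for the cone over $\Sigma$ gives
\begin{equation}\label{sphere}
\vol(\Sigma)\geq \vol(\mathbb S^k)\,\Theta(\Sigma,p),
\end{equation}
so that the totally geodesic spheres are the smallest minimal submanifolds. Sharp inequalities of this kind are known in several other spaces. For free boundary minimal submanifolds of the Euclidean ball they were proved by Fraser and Schoen \cite{FS} in dimension two and by Brendle \cite{Brendle} in general. Brendle and Hung \cite{BH} and Naff and Zhu \cite{NZ} treated minimal submanifolds through a prescribed point of a Euclidean or hyperbolic ball. Min and Seo \cite{MS} obtained a sharp bound for the Euclidean volume of complete minimal submanifolds of the Poincar\'e ball.

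In a flat torus $T=\R^n/\Lambda$, the corresponding problem is whether a curved object can be smaller than the subtori. To our knowledge it has been open, in general dimension and codimension, in each of the following three forms.

The first concerns minimal submanifolds. Vaaler \cite{Vaaler} proved that the central sections of the unit cube have volume at least $1$. Answering a question of Guth, Klartag \cite{Klartag} proved the same bound for the waists of the cube, and Akopyan, Hubard and Karasev \cite{AHK} treated the waists of rectangular tori. These results say nothing about an individual minimal submanifold of $\R^n/\Z^n$. Monotonicity in an embedded ball gives only the bound $2^{-k}\omega_k$, where $\omega_k$ is the volume of the unit $k$-ball.

The second concerns area-minimizing cycles, in particular modulo $2$, where calibrations are not available. Hastings \cite{Hastings} was led by the construction of quantum codes to ask how their volumes compare with those of subtori. If all subtori have volume at least $1$, then Euclidean monotonicity and the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS2} give the lower bound $\frac23(10\log n+20)^{-k}$. A loss depending on $n$ is unavoidable in that argument, even for $\Z^n$.

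The third concerns complex subvarieties. For a $d$-dimensional subvariety $X$ of an abelian variety with an ample line bundle $L$, the standard bound on Seshadri constants \cite{Nakamaye,Laz} gives $(L^d\cdot X)\geq\mult_pX$. Comparison with subtori suggests an extra factor $d!$. For theta divisors this stronger inequality is a theorem of Koll\'ar \cite{Kollar}.

In this paper we prove an optimal inequality in each of the three settings. Like Min and Seo \cite{MS}, we use a weighted monotonicity formula. They measure a minimal submanifold in a second metric, and they find a function whose Laplacian inequality is an equality on the totally geodesic model. The divergence theorem then produces a monotone quantity which runs from the density at a point to the total volume. On a torus the right function is a theta function. Heat kernels were used as weights by Cheng, Li and Yau \cite{CLY}, Huisken \cite{Huisken} and Hamilton \cite{Hamilton}. Our argument is sharp because Hamilton's matrix Harnack estimate is replaced by an inequality of Regev and Stephens-Davidowitz \cite{RS1}, which we recall in Section 2.

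In Section 3, we prove the monotonicity theorem and deduce the analogue of \eqref{sphere}.

\begin{theorem*}
Let $\Sigma$ be a $k$-dimensional closed minimal submanifold of the rectangular torus with side lengths $a_1\leq\dots\leq a_n$. Then for every $p\in\Sigma$,
\[
\vol(\Sigma)\geq a_1\cdots a_k\,\Theta(\Sigma,p).
\]
If $\vol(\Sigma)=a_1\cdots a_k$, then $\Sigma$ is a translate of a coordinate subtorus.
\end{theorem*}

For a general lattice the theta function is anisotropic. In Section 4, we cancel the anisotropy by measuring volume in a flat metric which moves with the weight. This is the main new construction of the paper. Its first application is given in Section 5. Here and below a \emph{subtorus} is a closed connected subgroup of any dimension. In particular $T$ itself is a subtorus, and so is $\{0\}$, which has volume $1$.

\begin{theorem*}
Let $T$ be a complex torus with a flat K\"ahler metric, and let $X\subset T$ be an analytic subvariety of pure dimension. Then for every $p\in X$,
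\[
\vol(X)\geq \mult_pX\cdot\min\{\vol(T'):T'\text{ is a complex subtorus of }T\}.
\]
In particular, $(L^d\cdot X)\geq d!\,\mult_pX$ whenever $L$ is ample and $d=\dim_{\mathbb C}X$.
\end{theorem*}

In Section 6, we apply the same construction to cycles.

\begin{theorem*}
Let $Z$ be a cycle in a flat torus $T$, with coefficients in $\Z$ or $\Z_2$, which is not homologous to zero. Then
\[
\vol(Z)\geq \min\{\vol(T'):T'\text{ is a subtorus of }T\}.
\]
\end{theorem*}

\noindent After rescaling, this shows that the $k$-systole of $T$ is attained by a subtorus at every vertex $k$ of the canonical polygon of $\Lambda$ (Corollary \ref{cor:sys}). Remark \ref{rem:open} says what is left open.

\section{Theta weights}

A \emph{positive matrix} is a symmetric positive definite $n\times n$ matrix. Such a matrix $g$ defines the flat metric $\ip{g\,\cdot}{\cdot}$ on $T=\R^n/\Lambda$, and the given metric corresponds to $g=I$. For a positive matrix $C$ with inverse $A$, put
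\[
\rho_C(x)=\sum_{\lambda\in\Lambda}e^{-\pi\ip{A(x+\lambda)}{x+\lambda}},\qquad
\theta_C(x)=\sum_{w\in\Lambda^*}e^{-\pi\ip{Cw}{w}}\cos 2\pi\ip wx,
\]
where $\Lambda^*$ is the dual lattice. By Poisson summation,
\begin{equation}\label{poisson}
\theta_C=\vol(T)(\det C)^{-1/2}\rho_C .
\end{equation}
Define
\[
f_C=\frac{\rho_C}{\rho_C(0)}=\frac{\theta_C}{\theta_C(0)},\qquad B(C)=-\frac1{2\pi}D^2\log f_C(0).
\]
The function $f_C$ is even and $0<f_C\leq1$. It tends uniformly to $1$ when the least eigenvalue of $C$ tends to infinity. Differentiating the two series, we get
\begin{align}
\ip{B(C)v}{v}&=\ip{Av}{v}-\frac{2\pi}{\rho_C(0)}\sum_{\lambda\in\Lambda}\ip{Av}{\lambda}^2e^{-\pi\ip{A\lambda}{\lambda}}\label{B1}\\
&=\frac{2\pi}{\theta_C(0)}\sum_{w\in\Lambda^*}\ip wv^2e^{-\pi\ip{Cw}{w}}.\label{B2}
\end{align}
Hence $0\leq B(C)\leq C^{-1}$, and $B(tI)$ decays exponentially as $t\to\infty$.

The next lemma and its proof are due to Regev and Stephens-Davidowitz.

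\begin{lem}[\cite{RS1}]\label{lem:RS}
At every point of $T$ we have $D^2\log f_C\geq-2\pi B(C)$.
\end{lem}

\begin{proof}
For a coset $c\in\Lambda/2\Lambda$ let $h_c(z)=\sum_{\lambda\in c}e^{-\frac\pi2\ip{A(z+\lambda)}{z+\lambda}}$. The map $(\lambda,\mu)\mapsto(\lambda+\mu,\lambda-\mu)$ is a bijection from $\Lambda\times\Lambda$ onto the pairs which are congruent modulo $2\Lambda$. The parallelogram law therefore gives
\[
\rho_C(x)\rho_C(y)=\sum_ch_c(x+y)h_c(x-y).
\]
In particular $\sum_ch_c(z)^2=\rho_C(z)\rho_C(0)$. By the Cauchy--Schwarz inequality,
\[
f_C(x)^2f_C(y)^2\leq f_C(x+y)f_C(x-y).
\]
Take logarithms and compare the terms of second order in $y$.
\end{proof}

The same bound holds for superpositions of translates of $f_C$.

\begin{lem}\label{lem:mix}
Let $\nu$ be a nonzero finite positive measure on $T$ and let $\phi=f_C*\nu$. Then
\[
E:=D^2\log\phi+2\pi B(C)\geq0 .
\]
Moreover, $B(C')\leq B(C)$ whenever $C'\geq C$.
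\end{lem}

\begin{proof}
By Lemma \ref{lem:RS}, the function $x\mapsto f_C(x-y)e^{\pi\ip{B(C)x}{x}}$ is log-convex on $\R^n$ for each $y$. H\"older's inequality shows that its integral with respect to $d\nu(y)$ is log-convex too, which means that $E\geq0$. If $C'\geq C$, then $\theta_{C'}$ is the convolution of $\theta_C$ with a possibly degenerate Gaussian measure. The second assertion is thus the first one for $\phi=f_{C'}$, evaluated at $0$.
\end{proof}

Let $g$ be a flat metric, $P\subset\R^n$ a subspace and $N$ a symmetric matrix. We write $\tr_PN=\sum_i\ip{Ne_i}{e_i}$, where $\{e_i\}$ is a $g$-orthonormal basis of $P$. The complement $P^\perp$, the gradient $\nabla\phi$, its component $\nabla^\perp\phi$ in $P^\perp$, and their lengths are also taken with respect to $g$. All of our results rest on the following pointwise inequality.

\begin{lem}\label{lem:key}
Let $C(t)$ be a smooth path of positive matrices and let $\phi=f_{C(t)}*\nu$, with $\nu$ independent of $t$. Suppose that $\dot C\geq g^{-1}$ at some time. Then at that time, for every subspace $P$,
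\begin{equation}\label{key}
4\pi\,\partial_t\phi-2\pi\phi\,\tr_PB(C)\geq\tr_PD^2\phi+\frac{|\nabla^\perp\phi|^2}{\phi}+\phi\,\tr_{P^\perp}E .
\end{equation}
The last two terms are nonnegative.
\end{lem}

\begin{proof}
The series for $\theta_C$ and \eqref{B2} give
\begin{equation}\label{heat}
4\pi\,\partial_t\theta_C=\tr(\dot C\,D^2\theta_C),\qquad \partial_t\log\theta_C(0)=-\tfrac12\tr(\dot C\,B(C)).
\end{equation}
Hence $4\pi\,\partial_t\phi=\tr(\dot CN)$, where
\[
N=D^2\phi+2\pi\phi B(C)=\phi E+\frac{D\phi\otimes D\phi}{\phi}.
\]
By Lemma \ref{lem:mix} we have $N\geq0$. Therefore
\[
\tr(\dot CN)\geq\tr(g^{-1}N)=\tr_PN+\tr_{P^\perp}N .
\]
Use the first expression for $N$ on $P$ and the second on $P^\perp$.
\end{proof}

\section{Monotonicity}

In this section $g=I$ and $C(t)=tI$. Submanifolds are immersed and have dimension $k\geq1$, and $\Theta(\Sigma,p)$ is the number of sheets through $p$. Let $b_1(t)\leq\dots\leq b_n(t)$ be the eigenvalues of $B(tI)$.

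\begin{thm}\label{thm:mono}
Let $\Sigma$ be a $k$-dimensional closed minimal submanifold of a flat torus $T$, and let $p\in T$. Then $F(t)=\int_\Sigma f_{tI}(x-p)\,dV$ satisfies
\begin{equation}\label{mono}
F'(t)\geq\tfrac12\big(b_1(t)+\dots+b_k(t)\big)F(t),
\end{equation}
and
\begin{equation}\label{limits}
\liminf_{t\to0}t^{-k/2}F(t)\geq\Theta(\Sigma,p),\qquad \lim_{t\to\infty}F(t)=\vol(\Sigma).
\end{equation}
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:key} to $\phi=f_{tI}(\cdot-p)$ and $P=T_x\Sigma$. Since $\Sigma$ is minimal, $\tr_PD^2\phi=\triangle_\Sigma\phi$, whose integral vanishes by the divergence theorem. This proves \eqref{mono}. Near $p$ we have $\phi\geq e^{-\pi|x-p|^2/t}/\rho_{tI}(0)$, and $\rho_{tI}(0)\to1$ as $t\to0$. Each sheet through $p$ thus contributes at least $(1-o(1))t^{k/2}$ to $F(t)$. Finally, $\phi\to1$ uniformly as $t\to\infty$.
\end{proof}

To identify the smallest eigenvalues for a rectangular torus, we need an elementary fact about Jacobi's function $\vartheta(s)=\sum_{j\in\Z}e^{-\pi sj^2}$.

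\begin{lem}\label{lem:eta}
The function $\eta(s)=-2s\vartheta'(s)/\vartheta(s)$ is decreasing for $s>0$.
\end{lem}

\begin{proof}
The identity $\vartheta(1/s)=\sqrt s\,\vartheta(s)$ gives $\eta(s)+\eta(1/s)=1$. Thus $0<\eta<1$, and it suffices to consider $s\geq1$. Put $m_r=\vartheta(s)^{-1}\sum_jj^re^{-\pi sj^2}$. Then $\eta=2\pi sm_2$, so $m_2\leq\frac1{2\pi}$. Since $m_4\geq m_2$,
\[
\frac{\eta'(s)}{2\pi}=m_2-\pi s(m_4-m_2^2)\leq m_2-\pi\Big(1-\frac1{2\pi}\Big)m_2<0. \qedhere
\]
\end{proof}

\begin{thm}\label{thm:rect}
Let $\Lambda=a_1\Z\times\dots\times a_n\Z$ with $0<a_1\leq\dots\leq a_n$, and let $\Sigma$ be a $k$-dimensional closed minimal submanifold of $T$. Then for every $p\in\Sigma$,
\begin{equation}\label{rect}
\vol(\Sigma)\geq a_1\cdots a_k\,\Theta(\Sigma,p).
\end{equation}
If $\vol(\Sigma)=a_1\cdots a_k$, then $\Sigma$ is a translate of a coordinate subtorus.
\end{thm}

\begin{proof}
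We may assume that $p=0$. The function $\theta_{tI}$ is a product of functions of one coordinate each, and $B(tI)$ is diagonal with entries $\eta(t/a_i^2)/t$. By Lemma \ref{lem:eta} these entries are nondecreasing in $i$, so
\[
b_i(t)=-2\frac d{dt}\log\vartheta(t/a_i^2).
\]
By \eqref{mono}, the function
\[
Q(t)=F(t)\prod_{i=1}^k\vartheta(t/a_i^2)
\]
is nondecreasing. We have $\vartheta(t/a_i^2)\geq a_i/\sqrt t$, and $\vartheta(t/a_i^2)\to1$ as $t\to\infty$. Hence \eqref{limits} gives \eqref{rect}.

Suppose that $\vol(\Sigma)=a_1\cdots a_k$. Then $Q$ is constant, so the last term of \eqref{key} vanishes on $\Sigma$ for every $t$. The matrix $E$ is diagonal with entries $E_i\geq0$, and $\tr_{P^\perp}E=\sum_iE_i|e_i^\perp|^2$ for the standard basis $\{e_i\}$. With $q_i=e^{-\pi t/a_i^2}$ we have
\[
E_i=\frac{8\pi^2}{a_i^2}\Big(1-\cos\frac{2\pi x_i}{a_i}\Big)q_i+O(q_i^2)\qquad\text{as }t\to\infty .
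\]
It follows that $e_i\in T_x\Sigma$ whenever $x_i\notin a_i\Z$. This can happen for at most $k$ indices, so $\Sigma$ lies in the union of the $k$-dimensional coordinate subtori. One of them contains an open piece of $\Sigma$. By analyticity it is covered by a component of $\Sigma$. Its volume is at least $a_1\cdots a_k$, so there is no other component and the covering has degree one.
\end{proof}

The eigenvalues are also easy to find when the lattice has enough symmetry, as the $E_8$ and Leech lattices do.

\begin{cor}\label{cor:irr}
Suppose that the linear isometries preserving $\Lambda$ act irreducibly on $\R^n$. Then every $k$-dimensional closed minimal submanifold $\Sigma$ of $T$ satisfies
\[
\vol(\Sigma)\geq\vol(T)^{k/n}\,\Theta(\Sigma,p).
\]
\end{cor}

\begin{proof}
The eigenspaces of $B(tI)$ are invariant, so $B(tI)$ is scalar. By \eqref{heat} and \eqref{mono}, $\theta_{tI}(0)^{k/n}F(t)$ is nondecreasing. We have $\theta_{tI}(0)\geq\vol(T)t^{-n/2}$ by \eqref{poisson}, and $\theta_{tI}(0)\to1$ as $t\to\infty$. Now apply \eqref{limits}.
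\end{proof}

\begin{rem}
In $\R^n/\Z^n$, equality holds in \eqref{rect} for any union of $k$-dimensional coordinate subtori and $p=0$. The proofs of the inequalities in this section use only the first variation formula, so they apply to stationary varifolds as well.
\end{rem}

\section{Moving metrics}

Now let $\Lambda$ be arbitrary. The term $\tr_PB$ in \eqref{key} depends on the plane $P$, and replacing it by its minimum loses information. However, if the metric moves by $\dot g=-B$, then the volume element of $P$ has logarithmic derivative $-\frac12\tr_PB$. The left side of \eqref{key} becomes $4\pi$ times the derivative of the weighted volume element.

To treat real and complex tori together, let $J$ be either the identity or an orthogonal complex structure on $\R^n$. A symmetric matrix $N$ is \emph{invariant} if $J^tNJ=N$, and a subtorus is \emph{invariant} if its tangent space is preserved by $J$. For an invariant positive matrix $C$ put
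\[
\widehat B(C)=\tfrac12\big(B(C)+J^tB(C)J\big).
\]
This matrix is invariant and nonincreasing in $C$, and $0\leq\widehat B(C)\leq C^{-1}$.

\begin{df}
An \emph{admissible pair} consists of smooth paths $g(t)$, $C(t)$ of invariant positive matrices, defined for $t\geq0$, such that
\[
\dot g=-\widehat B(C),\qquad \dot C\geq g^{-1},\qquad g(0)\geq C(0)^{-1},\qquad \lim_{t\to\infty}g(t)=I .
\]
\end{df}

\begin{lem}\label{lem:exp}
Every admissible pair satisfies $e^{-t}g(0)\leq g(t)\leq g(0)$.
\end{lem}

\begin{proof}
The upper bound holds because $\dot g\leq0$. Let $A=C^{-1}$ and $G=g-A$. Then
\[
\dot G=-\widehat B(C)+A\dot CA\geq-A+Ag^{-1}A=-G+Gg^{-1}G\geq-G .
\]
Thus $e^tG(t)\geq G(0)\geq0$. It follows that $\dot g\geq-A\geq-g$, so $e^tg(t)$ is nondecreasing.
\end{proof}

Each admissible pair will give the volume bound $1/\rho_{C(0)}(0)$. We now construct pairs for which this number approaches the volume of a subtorus.

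\begin{prop}\label{prop:path}
There are an invariant subtorus $T_0\subset T$ and a sequence of admissible pairs along which
\[
\rho_{C(0)}(0)\longrightarrow\frac1{\vol(T_0)} .
\]
\end{prop}

\begin{proof}
Put $g_0(t)\equiv I$, and define inductively
\begin{equation}\label{iter}
C_j(t)=g_j(0)^{-1}+\int_0^tg_j(s)^{-1}ds,\qquad g_{j+1}(t)=I+\int_t^\infty\widehat B(C_j(s))\,ds .
\end{equation}
Since $g_j$ is nonincreasing in $t$, we have $C_j(s)\geq(1+s)g_j(0)^{-1}$. By Lemma \ref{lem:mix} the last integrand decays exponentially, so the iteration is well defined. Clearly $g_1\geq g_0$. If $g_{j+1}\geq g_j$, then $C_{j+1}\leq C_j$, and hence $g_{j+2}\geq g_{j+1}$. Thus $g_j$ is nondecreasing and $C_j$ is nonincreasing in $j$. In particular, $(g_{j+1},C_j)$ is admissible for every $j$.

We next pass to the limit, in which the metric may become infinite in some directions. Let
\[
h(t)=\lim_jg_j(t)^{-1},\qquad \overline C(t)=\lim_jC_j(t)=h(0)+\int_0^th(s)\,ds .
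\]
By Lemma \ref{lem:exp}, $h(0)\leq h(t)\leq e^th(0)$. Therefore all the matrices $h(t)$ and $\overline C(t)$ have the same range $W$, which is preserved by $J$. Regard them as positive operators on $W$, and let $\overline g(t)$ and $\overline A(t)$ be their respective inverses on $W$. Write $A_j=C_j^{-1}$. From
\[
\ip{A_jv}{v}=\sup_w\big(2\ip vw-\ip{C_jw}{w}\big)
\]
and an exchange of two suprema, we see that $\ip{A_jv}{v}$ increases to $\ip{\overline Av}{v}$ if $v\in W$, and to $+\infty$ if $v\notin W$. The same holds for $g_j$ and $\overline g$. By dominated convergence,
\[
\rho_{C_j(t)}(0)\longrightarrow\overline\rho(t):=\sum_{\lambda\in\Lambda\cap W}e^{-\pi\ip{\overline A(t)\lambda}{\lambda}} .
\]
If $W=0$, then $\overline\rho(0)=1$ and we take $T_0=\{0\}$. Assume from now on that $W\neq0$.

For $v\in W$ and $\lambda\in\Lambda$, the Cauchy--Schwarz inequality and $xe^{-\pi x}\leq e^{-x}$ give
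\[
\ip{A_jv}{\lambda}^2e^{-\pi\ip{A_j\lambda}{\lambda}}\leq\ip{\overline Av}{v}\,e^{-\ip{A_j\lambda}{\lambda}} .
\]
The right side is summable in $\lambda$ and nonincreasing in $j$, and it tends to zero if $\lambda\notin W$. If $\lambda\in W$, then $\ip{A_jv}{\lambda}\to\ip{\overline Av}{\lambda}$ by polarization. Hence \eqref{B1} shows that $\ip{B(C_j)v}{v}$ increases to
\[
\ip{\overline Bv}{v}:=\ip{\overline Av}{v}-\frac{2\pi}{\overline\rho}\sum_{\lambda\in\Lambda\cap W}\ip{\overline Av}{\lambda}^2e^{-\pi\ip{\overline A\lambda}{\lambda}} .
\]
By monotone convergence in \eqref{iter}, we obtain on $W$
\[
\overline C(t)=\overline g(0)^{-1}+\int_0^t\overline g^{\,-1}ds,\qquad
\overline g(t)=I+\int_t^\infty\tfrac12\big(\overline B+J^t\overline BJ\big)\,ds .
\]
In particular both paths are $C^1$, and $\overline g(t)\to I$ and $\overline C(t)/t\to I$ as $t\to\infty$.

This limiting system has a first integral. Indeed, since $\overline g$ is invariant,
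\[
\frac d{dt}\log\det\overline g=-\tr(\overline g^{\,-1}\overline B),
\]
while
\begin{align*}
\frac d{dt}\big(\log\det\overline C-2\log\overline\rho\big)
&=\tr(\overline g^{\,-1}\overline A)-\frac{2\pi}{\overline\rho}\sum_{\lambda\in\Lambda\cap W}\ip{\overline g^{\,-1}\overline A\lambda}{\overline A\lambda}\,e^{-\pi\ip{\overline A\lambda}{\lambda}}\\
&=\tr(\overline g^{\,-1}\overline B).
\end{align*}
Adding these equations and using $\overline g(0)\overline C(0)=I$, we find
\begin{equation}\label{integral}
\overline\rho(0)=\frac{\overline\rho(t)}{\sqrt{\det\overline g(t)\,\det\overline C(t)}}\qquad\text{for all }t\geq0 .
\end{equation}

Let $T_0$ be the subtorus spanned by $\Lambda\cap W$ and let $r=\dim T_0$. Since $t\overline A(t)\to I$, comparison with Riemann sums for the Gaussian integral gives $t^{-r/2}\overline\rho(t)\to1/\vol(T_0)$. So the right side of \eqref{integral} is asymptotic to
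\[
t^{(r-\dim W)/2}/\vol(T_0).
\]
The left side is a positive constant. We conclude that $r=\dim W$ and $\overline\rho(0)=1/\vol(T_0)$. The tangent space of $T_0$ is then $W$, so $T_0$ is invariant.
\end{proof}

\section{Complex subvarieties}

Let $J$ be a complex structure. An analytic subvariety is minimal for every invariant flat metric, so the argument of Section 3 can be carried out while the metric moves. We use two classical facts about a subvariety $X$ of pure complex dimension $d$ (see \cite{Chirka}). First, integration over its regular part defines a closed current. Second, if $X$ is a closed subvariety of a Hermitian vector space, then $\vol(X\cap B_r(p))\geq\omega_{2d}r^{2d}\mult_pX$ for all $r$. Integrating in $r$, this gives
\begin{equation}\label{lelong}
\int_Xe^{-\pi|x-p|^2}\,dV\geq\mult_pX .
\end{equation}

\begin{thm}\label{thm:complex}
Let $T$ be a complex torus with a flat K\"ahler metric, and let $X\subset T$ be an analytic subvariety of pure dimension $d\geq1$. Then for every $p\in X$,
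\[
\vol(X)\geq \mult_pX\cdot\min\{\vol(T'):T'\text{ is a complex subtorus of }T\}.
\]
\end{thm}

\begin{proof}
Let $(g,C)$ be admissible. Put $\phi=f_{C(t)}(\cdot-p)$ and
\[
F(t)=\int_X\phi\,dV_{g(t)} .
\]
If $P$ is a tangent space of $X$, then $J$ maps $g$-orthonormal bases of $P$ to such bases, so $\tr_P\widehat B=\tr_PB$. Thus $\partial_t\,dV_g=-\frac12\tr_PB\,dV_g$, and Lemma \ref{lem:key} yields
\[
4\pi F'(t)=\int_X\big(4\pi\,\partial_t\phi-2\pi\phi\,\tr_PB\big)\,dV_g\geq\int_X\tr_PD^2\phi\,dV_g .
\]
The last integral is a constant multiple of $\int_Xi\partial\bar\partial\phi\wedge\omega_g^{d-1}$, where $\omega_g$ is the K\"ahler form of $g$. It vanishes because $X$ is a closed current. Hence $F$ is nondecreasing. Since $\phi\leq1$ and $g(t)\to I$, we get $F(0)\leq\vol(X)$.

Let $A=C(0)^{-1}$ and let $\widetilde X\subset\R^n$ be the preimage of $X$. Using $g(0)\geq A$ and \eqref{lelong} for the Hermitian metric $A$, we have
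\[
F(0)\geq\frac1{\rho_{C(0)}(0)}\int_{\widetilde X}e^{-\pi\ip{A(x-p)}{x-p}}\,dV_A\geq\frac{\mult_pX}{\rho_{C(0)}(0)} .
\]
Proposition \ref{prop:path} now gives $\vol(X)\geq\vol(T_0)\mult_pX$.
\end{proof}

\begin{cor}\label{cor:ab}
Let $L$ be an ample line bundle on a complex abelian variety $T$, and let
\[
\sigma=\min_{T'}h^0(T',L)^{1/\dim_{\mathbb C}T'}\geq1,
\]
where $T'$ runs over the nonzero abelian subvarieties. Then every subvariety $X$ of dimension $d\geq1$ satisfies
\[
(L^d\cdot X)\geq d!\,\sigma^d\mult_pX\qquad\text{for all }p\in X.
\]
In particular, the Seshadri constant of $L$ is at least $\sigma$.
\end{cor}

\begin{proof}
Take the flat K\"ahler form in the class $c_1(L)/\sigma$. By Wirtinger's formula, $\vol(X)=(L^d\cdot X)/(d!\,\sigma^d)$. By the Riemann--Roch theorem, an abelian subvariety $T'$ of dimension $j$ has volume $h^0(T',L)/\sigma^j\geq1$. Apply Theorem \ref{thm:complex}. The assertion on the Seshadri constant is the case $d=1$.
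\end{proof}

\begin{rem}
Corollary \ref{cor:ab} is sharp in every dimension and codimension. Equality holds for unions of coordinate subvarieties in a principally polarized product of elliptic curves, with $p=0$. If $X$ is the theta divisor of a principally polarized abelian variety of dimension $m$, the corollary reads $m!\geq(m-1)!\mult_pX$. This is Koll\'ar's bound $\mult_pX\leq m$.
\end{rem}

\section{Systoles}

Let $J=I$ and fix the coefficient group $\Z$ or $\Z_2$. A \emph{cycle} is a rectifiable chain $Z$ of finite mass and without boundary. It is \emph{nontrivial} if it is not homologous to zero. We write $\|Z\|_g$ for its mass measure in the metric $g$, and $\vol(Z)=\|Z\|_I(T)$. The \emph{$k$-systole} $\sys_k(T)$ is the infimum of the volumes of nontrivial $k$-cycles.

A cycle which is minimal in one flat metric need not be minimal in another, so we shall move the cycle too. We also need a substitute for \eqref{lelong}. It is a standard form of the clearing-out principle for mean curvature flow, and it comes from the following existence theorem. The theorem is due to Ilmanen \cite[Section 8]{Ilmanen}; see White \cite{White} for coefficients in $\Z_2$.

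\begin{prop}[\cite{Ilmanen,White}]\label{prop:Ilm}
Let $Z$ be a $k$-cycle in a closed Riemannian $n$-manifold, where $0<k<n$. There is a Brakke flow $\{\mu_\tau\}_{\tau\geq0}$ with $\mu_0=\|Z\|$ such that, for almost every $\tau>0$, there is a cycle $Z_\tau$ homologous to $Z$ with $\|Z_\tau\|\leq\mu_\tau$.
\end{prop}

\noindent The cycles $Z_\tau$ are the time slices of the space-time chain with boundary $Z$ produced by elliptic regularization.

\begin{lem}\label{lem:clear}
Let $Z$ be a nontrivial $k$-cycle in $T$, where $0<k<n$. Then for every positive matrix $C$,
\[
\max_{y\in T}\int\rho_C(x-y)\,d\|Z\|_{C^{-1}}(x)\geq1 .
\]
\end{lem}

\begin{proof}
After a linear change of variables, which changes the lattice, we may assume that $C=I$. Put $\Phi_{y,s}(x)=s^{-k/2}\rho_{sI}(x-y)$. Huisken's monotonicity formula \cite{Huisken}, which holds for Brakke flows, can be applied to the periodic lift of $\mu_\tau$ to $\R^n$. It gives
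\[
\int\Phi_{y,s}\,d\|Z_\tau\|\leq\int\Phi_{y,s}\,d\mu_\tau\leq\int\Phi_{y,s+4\pi\tau}\,d\|Z\| .
\]
Since $Z_\tau\neq0$, we can choose a point $y$ at which $\|Z_\tau\|$ has density at least $1$. Letting $s\to0$, we obtain $\max_y\int\Phi_{y,4\pi\tau}\,d\|Z\|\geq1$ for almost every $\tau$. By continuity this holds for $\tau=\frac1{4\pi}$.
\end{proof}

As with the M\"obius volume in \cite{MS}, we now consider all positions of the weight at once. It is convenient to replace the maximum over the translations by an $L^q$ norm. Fix an admissible pair $(g,C)$ and an exponent $q\geq2$, and define
\[
F_{t,Z}(y)=\int f_{C(t)}(x-y)\,d\|Z\|_{g(t)}(x),\qquad m_q(t)=\inf_Z\|F_{t,Z}\|_{L^q}.
\]
Here $Z$ runs over the nontrivial $k$-cycles, and the norm refers to the Haar probability measure $dy$ on $T$.

\begin{lem}\label{lem:mq}
For every $t_1>0$ we have $m_q(0)\leq m_q(t_1)$.
\end{lem}

\begin{proof}
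Fix $t\in(0,t_1]$ and a nontrivial cycle $Z$. Let $d\nu=F_{t,Z}^{\,q-1}dy$, and put $\phi=f_{C(t)}*\nu$. In $\partial_t\phi$ below, $\nu$ is held fixed. We move $Z$ by the vector field
\[
Y=\frac1{4\pi}\nabla\log\phi ,
\]
which is the velocity of the reverse heat flow, as in Kim and Milman \cite{KM}. Since $\phi$ is a superposition of translates of $f_{C(t)}$, we have $|D^i\phi|/\phi\leq\max_T(|D^if_{C(t)}|/f_{C(t)})$. So $Y$ and $DY$ are bounded independently of $Z$ and $t$. There is thus $h_0>0$, independent of $Z$ and $t$, such that $x\mapsto x+hY(x)$ is a diffeomorphism of $T$ isotopic to the identity for $0\leq h\leq h_0$. Let $Z_h$ be the image of $Z$. It is again nontrivial.

For $0\leq h\leq\min\{h_0,t\}$, the area formula gives
\[
F_{t-h,Z_h}(y)=\int f_{C(t-h)}\big(x+hY(x)-y\big)\,\mathcal J_h(x)\,d\|Z\|_{g(t)}(x).
\]
Here $\mathcal J_h(x)$ is the Jacobian of $I+h\,DY(x)$ on the tangent plane $P$ of $Z$ at $x$, from the metric $g(t)$ to the metric $g(t-h)$. After decreasing $h_0$, the first two $h$-derivatives of the logarithm of the integrand are bounded independently of $x$, $y$, $P$, $t$ and $Z$. It follows that
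\[
\psi(h)=\log\|F_{t-h,Z_h}\|_{L^q}
\]
satisfies $|\psi''|\leq K$, where $K$ does not depend on $t$ or $Z$.

Differentiating at $h=0$ and integrating first in $y$, we get
\[
\|F_{t,Z}\|_{L^q}^q\,\psi'(0)=\int\Big(-\partial_t\phi+\tfrac12\phi\,\tr_PB+D\phi(Y)+\phi\operatorname{div}_PY\Big)\,d\|Z\|_{g(t)} .
\]
By the choice of $Y$,
\[
4\pi\big(D\phi(Y)+\phi\operatorname{div}_PY\big)=\frac{|\nabla\phi|^2}{\phi}+\phi\,\tr_PD^2\log\phi=\tr_PD^2\phi+\frac{|\nabla^\perp\phi|^2}{\phi}.
\]
Lemma \ref{lem:key} shows that the integrand is nonpositive, so $\psi'(0)\leq0$. Hence $\psi(h)\leq\psi(0)+Kh^2$. Taking the infimum over $Z$, we obtain
\[
m_q(t-h)\leq e^{Kh^2}m_q(t).
\]
Apply this $N$ times with $h=t_1/N$, and let $N\to\infty$.
\end{proof}

\begin{thm}\label{thm:cycle}
Let $Z$ be a nontrivial $k$-cycle in a flat torus $T$, with coefficients in $\Z$ or $\Z_2$. Then
\[
\vol(Z)\geq \min\{\vol(T'):T'\text{ is a subtorus of }T\}.
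\]
\end{thm}

\begin{proof}
The cases $k=0$ and $k=n$ are obvious, so let $0<k<n$. Let $(g,C)$ be admissible. Since $f_C\leq1$ and $g(t)\to I$, Lemma \ref{lem:mq} gives
\[
m_q(0)\leq\lim_{t\to\infty}\|Z\|_{g(t)}(T)=\vol(Z).
\]
On the other hand, let $Z'$ be any nontrivial $k$-cycle. By Lemma \ref{lem:clear} and $g(0)\geq C(0)^{-1}$,
\[
\max F_{0,Z'}\geq\frac1{\rho_{C(0)}(0)} .
\]
The function $\log F_{0,Z'}$ is Lipschitz with constant $M=\max|D\log f_{C(0)}|$, which does not depend on $Z'$ or $q$. Therefore
\[
m_q(0)\geq\frac{\|e^{-M\operatorname{dist}(\cdot,0)}\|_{L^q}}{\rho_{C(0)}(0)} .
\]
Letting $q\to\infty$, we get $\vol(Z)\geq1/\rho_{C(0)}(0)$. By Proposition \ref{prop:path}, $\vol(Z)\geq\vol(T_0)$.
\end{proof}

Let $v_j$ be the least volume of a $j$-dimensional subtorus. The \emph{canonical polygon} of $\Lambda$, introduced by Stuhler and Grayson (see \cite{Grayson}), is the graph of the greatest convex function $\ell$ on $[0,n]$ with $\ell(j)\leq\log v_j$ for $j=0,\dots,n$.

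\begin{cor}\label{cor:sys}
For every flat torus $T$ and every $k$, with coefficients in $\Z$ or $\Z_2$,
\[
e^{\ell(k)}\leq\sys_k(T)\leq v_k .
\]
In particular $\sys_k(T)=v_k$ at every vertex of the canonical polygon, and
\[
\min_{1\leq k\leq n}\sys_k(T)^{1/k}=\min_{1\leq k\leq n}v_k^{1/k}.
\]
\end{cor}

\begin{proof}
A subtorus is a direct factor of the group $T$, so it is a nontrivial cycle. This gives the upper bound. For the lower bound, choose $s>0$ such that $\ell(j)\geq\ell(k)+(j-k)\log s$ for all $j$. After all lengths are divided by $s$, every subtorus has volume at least $s^{-k}e^{\ell(k)}$. Theorem \ref{thm:cycle} then gives $s^{-k}\sys_k(T)\geq s^{-k}e^{\ell(k)}$. The last identity follows because $\ell(k)\geq k\min_{j\geq1}\frac1j\log v_j$.
\end{proof}

\begin{rem}\label{rem:open}
If all inner products of vectors in $\Lambda$ are integers, then $v_j\geq1$ for all $j$, and so every nontrivial cycle has volume at least $1$. Hastings \cite{Hastings} conjectured that the $\Z_2$-systole satisfies $\sys_{n/2}(T)\geq c^nv_{n/2}$ for an absolute constant $c>0$. Corollary \ref{cor:sys} proves this with $c=1$ whenever $\log v_{n/2}=\ell(n/2)$. It does not prove the conjecture for all lattices, since $\log v_{n/2}$ can lie far above the polygon. We also do not know whether Theorem \ref{thm:cycle} holds for null-homologous minimal submanifolds of every flat torus, as it does for the tori in Theorem \ref{thm:rect} and Corollary \ref{cor:irr}.
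\end{rem}

\end{document}
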